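\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\one}{\mathbf 1}

\title{Weighted Factors with Delta-Matroid Constraints:\\
A Blossom Algorithm and a Linear Program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let each vertex of a graph carry a valuated even delta-matroid on its incident edges, given as a list of feasible sets and their values. A factor is an edge set that is feasible at every vertex. We find a maximum weight factor in deterministic strongly polynomial time. We also show that one family of parity inequalities gives an exact linear program for the problem. This extends Edmonds' weighted matching algorithm and his polytope theorem to all even delta-matroids, including those that no matrix represents. The class cannot be enlarged: adding any other parity-preserving vertex function to weighted matching gives an NP-hard problem. As an application we find maximum weight $f$-factors that avoid a list of edge-disjoint squares, when the weights are vertex-induced on those squares.
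\end{abstract}

\section{Introduction}

Matchings, $f$-factors and $T$-joins are all defined by a condition on the edges chosen at each vertex. It is natural to ask which conditions allow a weighted blossom algorithm. This paper answers the question for explicitly listed conditions that fix the parity of the degree.

We begin with the definitions. Write $\oplus$ for symmetric difference. For a function $w:2^S\to\mathbb Q\cup\{-\infty\}$ call $X\subseteq S$ {\em feasible} if $w(X)$ is finite. We say $w$ is a {\em valuation} if it has a feasible set and satisfies the following exchange property.

\begin{quote}
(EX) For feasible $X,Y$ and $i\in X\oplus Y$ there is $j\in (X\oplus Y)-i$ with
\[ w(X)+w(Y)\le w(X\oplus\{i,j\})+w(Y\oplus\{i,j\}). \]
\end{quote}

These are the valuated delta-matroids of Dress and Wenzel \cite{DW}. Every valuated matroid is a valuation. So is every linear function restricted to the feasible sets of an even delta-matroid \cite{Wenzel}.

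Let $G=(V,E)$ be a loopless multigraph with $m$ edges. Each vertex $v$ has a valuation $w_v$ on its set $\delta(v)$ of incident edges. A {\em factor} is a set $F\subseteq E$ with every $F\cap\delta(v)$ feasible. Its {\em weight} is $\sum_v w_v(F\cap\delta(v))$. Ordinary edge weights can be absorbed into the $w_v$. The input lists the feasible sets of each vertex with their values. In the language of constraint satisfaction this is a valued Boolean edge-CSP.

\begin{theorem}\label{thm:alg}
A maximum weight factor can be found, or the graph shown to have no factor, in deterministic strongly polynomial time.
\end{theorem}

The algorithm proves optimality with the following linear program. It has a variable $x_{v,A}\ge0$ for each vertex $v$ and each feasible $A\subseteq\delta(v)$, and a variable $x_e$ for each edge. It maximizes $\sum w_v(A)x_{v,A}$ subject to
\begin{align}
\sum_A x_{v,A}=1,\qquad \sum_{A\ni e}x_{v,A}&=x_e
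 &&v\in V,\ e\in\delta(v),\label{eq:local}\\
\sum_{v\in T}\ \sum_{A:\,|A\cap D|\text{ even}}x_{v,A}
+\sum_{v\notin T}\ \sum_{A:\,|A\cap D|\text{ odd}}x_{v,A}&\ge1
 &&D\subseteq E,\ T\subseteq V,\ |T|\text{ odd}.\label{eq:cut}
\end{align}
Inequality \eqref{eq:cut} says that $T$ is not the set of odd-degree vertices of $F\cap D$. For perfect matching, taking $D$ to be the edges inside $T$ gives Edmonds' inequality $x(\delta(T))\ge1$.

\begin{theorem}\label{thm:lp}
The linear program is feasible if and only if a factor exists. In that case its optimum is the maximum weight of a factor. In particular its projection to the variables $x_e$ is the convex hull of the factors.
\end{theorem}

Call a function {\em parity-preserving} if it has a feasible set and all its feasible sets have the same parity. A {\em matching vertex} has value 0 on single edges and $-\infty$ on all other sets. The next theorem shows that (EX) is the exact boundary among parity-preserving functions.

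\begin{theorem}\label{thm:hard}
Let $\psi$ be a fixed parity-preserving function that is not a valuation. Finding a maximum weight factor is NP-hard in edge-weighted graphs whose vertices are matching vertices or carry copies of $\psi$.
\end{theorem}

\begin{center}
\begin{tabular}{|p{5.3cm}|p{3.9cm}|p{5.2cm}|}\hline
Constraints & Existence & Maximum weight\\ \hline
degrees & Tutte \cite{Tutte}, Edmonds \cite{Edmonds} & Edmonds \cite{Edmonds}; see also \cite{GS}\\ \hline
valuated matroids, bipartite $G$ & matroid intersection & Murota \cite{Murota96}\\ \hline
linear matroids & Lov\'asz \cite{Lovasz} & Iwata and Kobayashi \cite{IK}\\ \hline
linear delta-matroids & Geelen et al.\ \cite{GIM} & Koana and Wahlstr\"om \cite{KW} (randomized, pseudopolynomial)\\ \hline
edge-disjoint forbidden triangles & Hartvigsen \cite{Hartvigsen} & Kobayashi \cite{Kobayashi}\\ \hline
edge-disjoint forbidden squares & Iwamasa et al.\ \cite{IKT} & this paper (vertex-induced weights)\\ \hline
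all even delta-matroids, listed & Kazda et al.\ \cite{KKR} & this paper\\ \hline
\end{tabular}

\medskip
{\bf Table 1:} Tractable factor problems. Rows 2--4 do not need explicit lists.
\end{center}

The closest earlier result is due to Kazda, Kolmogorov and Rol\'inek \cite{KKR}. They decide whether a factor exists, and more generally minimize the number of edges whose two ends disagree. Their algorithm has no weights or dual variables, and they ask for a min-max formula. Theorem~\ref{thm:lp} provides one in linear programming form. We know of no earlier polynomial or pseudopolynomial algorithm for the weighted problem, even with linear weights and bounded degree. The lists cannot be replaced by oracles, since matroid parity needs exponentially many oracle calls \cite{JK,Lovasz}.

Our starting point was the paper of Gabow and Sankowski \cite{GS}. It solves weighted $f$-factors with determinants and asks whether algebraic formulations exist for triangle-free and square-free 2-factors. The constraint imposed by one forbidden square turns out to be the V\'amos matroid (Section~\ref{sec:app}), which has no matrix representation. Theorem~\ref{thm:alg} does not need one. Say that edge weights are {\em vertex-induced} on a subgraph $Q$ if some function $\pi_Q$ gives each edge $uv$ of $Q$ the weight $\pi_Q(u)+\pi_Q(v)$.

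\begin{corollary}\label{cor:squares}
Fix $t$. Let $\mathcal K$ be a list of edge-disjoint $t$-regular complete multipartite subgraphs of $G$, with the edge weights vertex-induced on each of them. A maximum weight $f$-factor containing no member of $\mathcal K$ can be found in strongly polynomial time.
\end{corollary}

For $t=2$ the members are triangles and squares. Earlier weighted algorithms for squares use the same assumption on the weights. They allow squares to overlap, but need $G$ to be bipartite \cite{Makai,Takazawa} or subcubic \cite{BK}. Kobayashi \cite{Kobayashi} treats edge-disjoint triangles with local variables and strengthened blossom inequalities, a forerunner of Theorem~\ref{thm:lp}.

We turn to the method. The framework is Edmonds' primal-dual algorithm. As in \cite{Gabow,GS}, a blossom appears as the symmetric difference of two optimal solutions, one with a deficit and one with a surplus at the same place. We also take from those papers the use of perturbed weights to remove ties. As in \cite{KKR}, shrinking replaces a cycle of variables by new variables, exactly one of which is to be chosen.

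The contraction of \cite{KKR} restricts the constraints. Ours relaxes them. Each time the cycle passes through a vertex we replace the two variables it uses by their sum modulo 2. This preserves (EX) and makes the dual variable of the blossom a linear term.

The difficulty is to undo the relaxation. A matching blossom can always be rematched to fit the rest of the solution. Here a vertex may lie on many blossoms and on augmenting paths as well, so the exchanges that formed a blossom can disappear. We show that they persist as long as the blossom has a positive dual and each of its variables is zero in some tight configuration (Lemma~\ref{lem:transfer}). To maintain the second condition the algorithm lowers the duals of certain blossoms that its search has not reached.

\paragraph*{Organization of the paper}
Sections~\ref{sec:def} and~\ref{sec:prelim} fix notation and recall two facts about valuations. Section~\ref{sec:blossoms} defines blossoms and derives their properties. Section~\ref{sec:alg} gives the algorithm and Section~\ref{sec:lp} proves Theorem~\ref{thm:lp}. Section~\ref{sec:app} proves Corollary~\ref{cor:squares} and Theorem~\ref{thm:hard}. Section~\ref{sec:open} lists open problems.

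\section{Problem definitions}\label{sec:def}

Cut each edge into two {\em half-edges}, one at each end. Let $S=\{1,\ldots,2m\}$ be the set of half-edges. A {\em configuration} is a set $\alpha\subseteq S$. It chooses a set $\alpha_v\subseteq\delta(v)$ at every vertex. An edge is {\em consistent} if $\alpha$ contains both of its halves or neither. The factors correspond to the configurations in which every $\alpha_v$ is feasible and every edge is consistent. To {\em flip} a set of elements is to take the symmetric difference with it.

We work with the perturbed weight
\[ w(\alpha)=\sum_v w_v(\alpha_v)+\sum_{h\in\alpha}\epsilon^h. \]
Here $\epsilon$ is a formal positive infinitesimal. All weights and duals are rational polynomials in $\epsilon$ of degree at most $2m$, compared lexicographically starting from the constant term. A maximum factor for $w$ is maximum for the given weights. Let $\chi_\alpha$ be the incidence vector of $\alpha$. For feasible configurations and integers $\lambda_\alpha$,
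\begin{equation}\label{eq:generic}
\sum\lambda_\alpha w(\alpha)=0\quad\text{implies}\quad\sum\lambda_\alpha\chi_\alpha=0.
\end{equation}
Facts about real valuations apply to these values too, since a small real $\epsilon$ preserves any finite set of comparisons.

\section{Preliminaries on valuations}\label{sec:prelim}

Property (EX) is clearly preserved by direct sums, by adding a linear function, and by complementing an element. Thus $w$ is a valuation on $S$. The first lemma is standard.

\begin{lemma}\label{lem:pairs}
Let $X,Y$ be feasible for a valuation $g$. Then $X\oplus Y$ has a partition into pairs $Q$ such that
\[ g(Y)-g(X)\le\sum_Q\big(g(X\oplus Q)-g(X)\big). \]
\end{lemma}

\begin{proof}
Property (EX) gives the first pair $Q$. Apply induction to $X$ and $Y\oplus Q$.
\end{proof}

So all feasible sets have the same parity, and a feasible $X$ is a maximizer if no flip of a pair improves it. If $X$ and $Y$ are maximizers then so is each $X\oplus Q$ in the lemma, and so are both sets produced by (EX).

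To {\em merge} two elements $i,j$ is to replace them by one element $p$ that is present when exactly one of $i,j$ is. The value of a set in the merged function is the larger value of its two preimages.

\begin{lemma}\label{lem:merge}
Merging two elements of a valuation gives a valuation.
\end{lemma}

\begin{proof}
We use the aggregation theorem of Kobayashi, Murota and Tanaka \cite{KMT}. It concerns functions $g$ on $\mathbb Z^k$ with the following property, which is (EX) when the domain consists of 0--1 vectors. For $x,y$ in the domain and a unit step $s$ from $x$ toward $y$, some unit step $s'$ from $x+s$ toward $y$ has $g(x)+g(y)\le g(x+s+s')+g(y-s-s')$. The theorem says that the property survives when two coordinates are replaced by their sum, with values maximized over preimages.

Take the direct sum of the given valuation and the zero valuation on the even subsets of three new elements $i',j',p$. Replace $i,i'$ by their sum and $j,j'$ by their sum. Then fix both sums at 1, which clearly preserves the property. The result is the merged function.
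\end{proof}

\section{Blossoms}\label{sec:blossoms}

This section defines blossoms and their duals, states the invariant of the algorithm, and proves three lemmas about it.

\subsection{Ports and nodes}

A {\em port} is a function $p(\alpha)=(|\alpha\cap S_p|+c_p)\bmod 2$ on configurations. Its {\em support} $S_p$ is a nonempty set of half-edges at one vertex, and $c_p$ is a constant. The port is {\em on} if its value is 1 and {\em off} otherwise. A {\em node} $N$ is a set of ports. Its {\em count} $n_N(\alpha)$ is the number of its ports that are on.

Each edge $e$ is a node with two ports. They are supported on the two halves of $e$ and have different constants. Thus $n_e(\alpha)=1$ exactly when $e$ is consistent. Interchanging the constants interchanges the counts 0 and 2. We fix a maximizer $\alpha_0$ of $w$ and choose the constants so that $n_e(\alpha_0)\le1$ for all $e$.

The other nodes are {\em blossoms}. They form a list $B_1,\ldots,B_k$ in order of creation. For each {\em level} $l=0,\ldots,k$ there is a set of ports $P_l$, partitioned into the nodes that are {\em maximal at level $l$}. At level 0 these nodes are the edges. Blossom $B=B_l$ is specified by three items.

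\begin{itemize}
\item Its {\em children} $N_1,\ldots,N_r$, $r\ge1$, are distinct nodes that are maximal at level $l-1$. Indices are cyclic.
\item Its {\em cycle ports} are $2r$ distinct ports $i_t\in N_t$, $j_t\in N_{t+1}$. The two ports of each {\em pair} $\{i_t,j_t\}$ are at the same vertex.
\item Its {\em pattern} $Z$ is a set of cycle ports. It contains neither cycle port of $N_1$ and exactly one cycle port of each other child.
\end{itemize}

The blossom {\em creates} the {\em merged ports}
\[ p_t=\big(i_t+j_t+|Z\cap\{i_t,j_t\}|\big)\bmod2,\qquad t=1,\ldots,r. \]
So $p_t$ is off when its pair agrees with $Z$ on both ports or on neither. The set $P_l$ is $P_{l-1}$ with each pair replaced by its merged port. The ports of $B$ are the $p_t$ and the ports of its children that are not cycle ports. At level $l$ the node $B$ replaces its children. Note that every port of a blossom is a merged port, because an edge child has no port besides its two cycle ports.

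Each blossom reduces the number of ports, so $k\le 2m$. We write $P=P_k$, and {\em maximal} with no qualification refers to level $k$. Deleting a maximal blossom leaves a valid list.

Let $E(B)$ be the set of edges that descend from $B$. Since $|Z|=r-1$, every configuration satisfies
\begin{equation}\label{eq:parity}
n_B-1\equiv\sum_t(n_{N_t}-1)\equiv\sum_{e\in E(B)}(n_e-1)\pmod2.
\end{equation}

Let $\one_N$ denote the unit vector of node $N$. Let $a_t$ be the change in the counts of the children when pair $t$ is flipped in $Z$. Then $a_1+\cdots+a_t=\one_{N_1}\pm\one_{N_{t+1}}$ for $t<r$, and $a_1+\cdots+a_r=2\cdot\one_{N_1}$. Hence
\begin{equation}\label{eq:lattice}
\text{every integer vector on the children with even sum is an integer combination of the $a_t$.}
\end{equation}

The ports of all levels form a binary forest in which $p_t$ is the parent of $i_t$ and $j_t$. A {\em frontier} $\Pi$ is a set of these ports whose supports partition $S$. Each $P_l$ is a frontier. The {\em projection} $\Pi(\alpha)$ is the set of ports of $\Pi$ that are on. It determines the values of all ports above $\Pi$.

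\subsection{The dual variables}

Each node $N$ has a dual $y(N)$, which is nonnegative if $N$ is a blossom. Define
\[ L(\alpha)=w(\alpha)+\sum_N y(N)\big(n_N(\alpha)-1\big),\qquad L^*=\max_\alpha L(\alpha). \]
In a factor every edge has count 1, so by \eqref{eq:parity} every blossom has count at least 1. Therefore
\begin{equation}\label{eq:weak}
w(\alpha)\le L(\alpha)\le L^*\quad\text{for every factor }\alpha.
\end{equation}
A configuration is {\em tight} if it attains $L^*$. A subset of a frontier is {\em tight} if it is the projection of a tight configuration. A pair of ports is {\em tight at $X$} if flipping it in $X$ gives a tight set.

Put $\bar y(p)=\sum_{N\ni p}y(N)$. Up to a constant, $L=w+\sum_p\bar y(p)\,p$. This is a sum of terms that each depend on one vertex. So we can maximize $L$, with or without a prescribed projection, by scanning the input lists.

For a frontier $\Pi$ and $Y\subseteq\Pi$ define
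\[ g_\Pi(Y)=\max\{L(\alpha):\Pi(\alpha)=Y\},\qquad
U_\Pi(Y)=\sum_{p\text{ strictly above }\Pi}\bar y(p)\,p(Y). \]

\begin{lemma}\label{lem:frontier}
The function $g_\Pi-U_\Pi$ is a valuation. This remains true if arbitrary multiples of ports at or below $\Pi$ are added to $L$. In particular $g=g_P$ is a valuation.
\end{lemma}

\begin{proof}
Work up the forest from the leaves to $\Pi$. The function is obtained from $w$ by complementing elements, adding linear terms and constants, and merging. Apply Lemma~\ref{lem:merge}.
\end{proof}

Let $p$ be created by $B_l$ from the pair $\{i,j\}$, and let $\alpha$ be tight with $p$ off. Say $p$ is {\em reversible at $\alpha$} if $P_{l-1}(\alpha)\oplus\{i,j\}$ is tight. To {\em reverse} $p$ is to pass to a tight configuration with that projection. This changes no port of level $l$ or higher. It may change ports that lie below $P_{l-1}$.

\begin{definition}
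A blossom list with duals is a {\em structure} if it satisfies the following conditions.

{\rm(I1)} Every blossom has $y(B)>0$.

{\rm(I2)} Every merged port of $P$ is off in some tight configuration.

{\rm(I3)} Every merged port is reversible at every tight configuration in which it is off.
\end{definition}

A configuration {\em clears} a merged port $p$ if $p$ and all its ancestors are off. Suppose the ancestor of $p$ in $P$ (possibly $p$ itself) is off in a tight $\alpha$. Descend from that ancestor to $p$, and reverse the current port whenever the next one is on. If (I3) holds, this {\em descent} gives a tight configuration that clears $p$ and has projection $P(\alpha)$.

\subsection{Consequences of the invariant}

For $X\subseteq P$ let $n(X)$ be the vector of counts of the maximal nodes. A {\em partial solution} is a tight set $X\subseteq P$ with all these counts at most 1. A node of count 0 is {\em exposed}.

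\begin{lemma}\label{lem:lift}
In a structure, every partial solution $X$ is the projection of a tight configuration in which all nodes have count at most 1. Such a {\em lift} can be found in polynomial time. Its inconsistent edges all descend from exposed maximal nodes.
\end{lemma}

\begin{proof}
Start with any tight configuration with projection $X$. Process the blossoms from last to first. When we reach $B$ its count is at most 1. We reverse some of the ports it creates so that every child has count 1, except for one child of count 0 if $B$ is exposed. This does not disturb the counts that were settled earlier.

{\bf Case} {\it all $p_t$ are off:} Reversals bring the cycle ports to the pattern $Z$. This suffices if $B$ is exposed. Otherwise one non-cycle port is on, say in $N_u$. Starting from $Z$, reverse either $p_1,\ldots,p_{u-1}$ or $p_u,\ldots,p_r$. Both choices leave exactly one cycle port on in each child other than $N_u$. One of the two leaves none on in $N_u$, as desired.

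{\bf Case} {\it $p_u$ is on:} No other port of $B$ is on. For the $r-1$ indices $t=u+1,\ldots,u-1$ in cyclic order, reverse $p_t$ if necessary to give $N_t$ count 1. Now $N_u$ has count at most 2, and the count is odd by \eqref{eq:parity}.
\end{proof}

The next lemma is the only place where the perturbation is used. A {\em balanced combination} is a formal integer combination of tight sets, or of tight configurations, whose coefficients sum to 0. Its counts and its incidence vector are defined by linearity.

\begin{lemma}\label{lem:rigid}
In a structure, let $\Gamma$ be a balanced combination of tight subsets of $P$ with $n(\Gamma)=0$. Then the incidence vector of $\Gamma$ is even on every port. In particular two tight sets with the same counts are equal.
\end{lemma}

\begin{proof}
Replace each set by a tight configuration projecting to it. Process the blossoms from last to first. When we reach $B=B_l$, assume the counts of $\Gamma$ vanish on all nodes that are maximal at some level $\ge l$. By \eqref{eq:parity} the counts of the children of $B$ have an even sum.

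Each $p_t$ is off in some tight $\alpha$, by (I2) and descent. Reverse it to get $\alpha'$. The difference $\alpha'-\alpha$ vanishes on all ports of levels $\ge l$ and has counts $\pm a_t$ on the children. By \eqref{eq:lattice} we can add integer multiples of these differences to $\Gamma$ so that the counts of the children vanish too.

We end with a balanced combination $\sum\lambda_\alpha\alpha$ in which every count vanishes. Its incidence vector on $P$ is the original one. Now $\sum\lambda_\alpha w(\alpha)=\sum\lambda_\alpha L(\alpha)=0$, so \eqref{eq:generic} gives $\sum\lambda_\alpha\chi_\alpha=0$. Ports are affine functions modulo 2. Hence $\sum\lambda_\alpha p(\alpha)$ is even for every port $p$.
\end{proof}

\subsection{Why reversibility persists}

A change of duals creates new tight configurations, and (I3) must hold for them as well. The following lemma shows that it is enough to check one projection.

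\begin{lemma}\label{lem:transfer}
Assume {\rm(I1)}. Let a tight $\alpha$ clear the merged port $p$. Suppose $p$ is reversible at every tight configuration that clears $p$ and has projection $P(\alpha)$. Then $p$ is reversible at every tight $\beta$ in which it is off.
\end{lemma}

\begin{proof}
Let $B_l$ create $p$ from $\{i,j\}$. Since $p$ is off in both $\alpha$ and $\beta$, they agree on both of $i,j$ or on neither. Reversing $p$ in $\alpha$ if necessary, assume they agree on neither.

Let $\Pi$ be the coarsest frontier containing $i$ and $j$. The ports above $\Pi$ are $p$ and its ancestors. Each of them has $\bar y>0$, since it belongs only to blossoms. Every port of $P_{l-1}$ is at or below $\Pi$.

Modify $L$ by subtracting a penalty $\eta$ for each port of $P_{l-1}-\{i,j\}$ on which a configuration disagrees with $\beta$. Choose $\eta>0$ so that $2m\eta$ is less than $\bar y(p)$ and less than every positive difference between finite values of $L$. Let $h$ be the function $g_\Pi$ for the modified $L$, and let $U=U_\Pi$. Then $h\le L^*$, and $h-U$ is a valuation by Lemma~\ref{lem:frontier}.

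Put $A=\Pi(\alpha)$ and $Y=\Pi(\beta)$. We have $h(Y)=L^*$ and $h(A)\ge L^*-2m\eta$. Furthermore
\begin{equation}\label{eq:equal}
h(A\oplus\{i,j\})=h(A).
\end{equation}
To see this, note that both sets are tight. By the choice of $\eta$ both maxima are attained by tight configurations. These clear $p$ and have projection $P(\alpha)$. So we can reverse $p$ in either of them, and doing so does not change the penalty.

Apply (EX) for $h-U$ to $A$, $Y$ and $i$. We get a port $x$ such that $A'=A\oplus\{i,x\}$ and $Y'=Y\oplus\{i,x\}$ satisfy
\[ h(A')+h(Y')\ge h(A)+h(Y)+\Delta,\qquad \Delta=U(A')+U(Y')-U(A)-U(Y). \]
Suppose $x\ne j$. Then $p$ is on in both $A'$ and $Y'$. An ancestor of $p$ that changes is turned on in $A'$, which makes up for any loss in $Y'$. So $\Delta\ge2\bar y(p)$ and $h(A')+h(Y')>2L^*$, a contradiction.

Thus $x=j$ and $\Delta=0$. Now \eqref{eq:equal} gives $h(Y\oplus\{i,j\})\ge h(Y)=L^*$. A configuration attaining this value is tight and pays no penalty. Its projection to $P_{l-1}$ is $P_{l-1}(\beta)\oplus\{i,j\}$.
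\end{proof}

\section{The weighted factor algorithm}\label{sec:alg}

The algorithm maintains a structure and a partial solution $X$. It works in phases, each of which removes two exposed maximal nodes. This section describes the search, the shrinking of a blossom and the dual step. Then it assembles the algorithm and bounds its time. Unless stated otherwise, nodes are maximal and ports belong to $P$.

\subsection{The search}

The search starts from an exposed node $R$, the {\em root}. For a port $i$ of node $N$ and a set $Y$ let $a_Y(i)$ be the change in counts caused by flipping $i$. It equals $-\one_N$ if $i\in Y$ and $+\one_N$ otherwise.

The search records {\em labels} of the form $s=\pm\one_N$. With each label it stores a tight set $X_s$ such that
\begin{equation}\label{eq:label}
n(X_s)=n(X)+\one_R+s.
\end{equation}
It first records $-\one_R$, with the set $X$. Then it applies the following rule to each recorded label $s$.

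\begin{quote}
Examine every pair $\{i,j\}$ that is tight at $X_s$ and has $a_{X_s}(i)=-s$. Let $s'=a_{X_s}(j)$. If $s'$ is new, record it with the set $X_s\oplus\{i,j\}$. If both $s'$ and $-s'$ are now recorded, stop with a {\em conflict}.
\end{quote}

A search that ends without a conflict is {\em closed}. For a closed search put $\sigma(N)=1$ if $-\one_N$ is recorded, $\sigma(N)=-1$ if $+\one_N$ is recorded, and $\sigma(N)=0$ otherwise. The {\em gain} of a set $Y$ is $\sigma\cdot(n(Y)-n(X))$. The gain of a port $i$ is $\sigma\cdot a_X(i)$, and the gain of a pair is the sum for its two ports. Every $X_s$ has gain 0.

The next lemma uses only the fact that $g$ is a valuation.

\begin{lemma}\label{lem:closed}
After a closed search no tight set has positive gain.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{lem:pairs} gives a pair $\{i,j\}$, tight at $X$, where $i$ has gain 1 and $j$ has gain at least 0. Choose it so that the node $N$ of $i$ was labeled as early as possible. The label of $N$ is $s=-a_X(i)$.

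The set $X\oplus X_s$ consists of ports in nodes labeled before $N$, plus one port of $N$ if $N\ne R$. That port has gain $-1$. So $i\notin X\oplus X_s$.

Apply (EX) to $X_s$, $Y=X\oplus\{i,j\}$ and $i$. It gives $x\in (X_s\oplus Y)-i$ with $X_s\oplus\{i,x\}$ and $Y\oplus\{i,x\}$ both tight. The search examined the pair $\{i,x\}$. So $a_{X_s}(x)$ is a recorded label, and $\sigma\cdot a_{X_s}(x)=-1$.

If $x=j$ then $X$ and $X_s$ agree on $j$, so $j$ has gain $-1$, which is false. Hence $x\in X\oplus X_s$ and $x$ has gain 1. It therefore lies in a node labeled before $N$. But $Y\oplus\{i,x\}=X\oplus\{x,j\}$ is tight. This contradicts the choice of $\{i,j\}$.
\end{proof}

\subsection{Shrinking a blossom}

Suppose the search in a structure has a conflict at node $N$. Let $X^-$ and $X^+$ be the sets stored with $-\one_N$ and $+\one_N$. Counts are nonnegative, so \eqref{eq:label} shows that $N=R$ or $N$ has count 1 in $X$. Thus $X^-$ is a partial solution, with $N$ exposed in place of $R$. The set $X^+$ has count 2 at $N$ and the same counts as $X^-$ elsewhere.

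It follows that $X^-\oplus X^+$ contains two ports of $N$, neither of them in $X^-$. From any other node it contains no port, or two ports of which exactly one is in $X^-$. Lemma~\ref{lem:pairs} partitions it into pairs that are tight at $X^-$. Both ports of a pair are at one vertex, since the feasible sets at each vertex have a fixed parity.

The pairs link the nodes into disjoint cycles. The cycle through $N$ defines a blossom $B$ with $N_1=N$, whose pattern is the set of its cycle ports in $X^-$. To {\em shrink} $B$ we append it to the list with $y(B)=0$, replace $X$ by the projection of $X^-$, and make $B$ the root. The function $L$ does not change. The new $X$ is a partial solution in which $B$ is exposed.

\begin{lemma}\label{lem:shrink}
{\rm(i)} Every port created by $B$ is reversible at every tight configuration that projects to the new $X$.

{\rm(ii)} The search from the new $X$ with root $B$ is closed.
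\end{lemma}

\begin{proof}
We start with a claim about the structure before shrinking.

\medskip\noindent{\bf Claim.} {\it Let $\Gamma$ be a balanced combination of tight sets whose counts vanish outside the children of $B$. The ports on which $\Gamma$ is odd form a union of pairs of $B$.}\medskip

All tight sets have the same parity, so the counts of $\Gamma$ have an even sum. By \eqref{eq:lattice} they can be cancelled by integer multiples of the differences $(X^-\oplus\{i_t,j_t\})-X^-$. Lemma~\ref{lem:rigid} now gives the claim.

(i) The configurations in question had projections of the form $X^-\oplus W$, with $W$ a union of pairs. We show that all sets of this form are tight. Suppose $Y=X^-\oplus W$ is tight and $W$ omits pair $t$. Apply (EX) to $Y$, $X^-\oplus\{i_t,j_t\}$ and $i_t$. We get a tight set $Y\oplus\{i_t,x\}$ with $x$ a cycle port. The claim, applied to the difference of this set and $X^-$, forces $x=j_t$. Induction on $|W|$ completes the argument.

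(ii) A conflict would give two distinct tight sets whose counts add up to $2n(X)+2\cdot\one_B$. Let $Y^-,Y^+$ be tight sets of the previous level that project to them. The claim applies to $Y^-+Y^+-2X^-$. So $Y^-\oplus Y^+$ is a union of pairs of $B$. Then $Y^-$ and $Y^+$ have the same projection, a contradiction.
\end{proof}

\subsection{The dual step}

A dual step follows a closed search. There are two kinds. A {\em short} step is made right after shrinking, using the search of Lemma~\ref{lem:shrink}(ii). A {\em full} step is made in a structure, when the search has labeled no exposed node other than the root. In both situations (I2) holds, since the ports of a blossom that has just been shrunk are off in $X$.

If a blossom has a port in $X$, call that port its {\em base}. A {\em partner} of a base $q$ is a port $h$ such that $\{q,h\}$ is tight at $X$. By (I2) and Lemma~\ref{lem:pairs} every base has a partner. Moving the duals in the direction $\sigma$ could leave a base with none. So we first extend $\sigma$ by the following rule.

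\begin{quote}
While some blossom $N$ with $\sigma(N)=0$ has a base whose partners all have gain $-1$, set $\sigma(N)=-1$.
\end{quote}

Gains always refer to the current $\sigma$. The sets $X_s$ keep gain 0, by \eqref{eq:label}.

\begin{lemma}\label{lem:direction}
After the extension no tight set has positive gain. Every merged port of $P$ is off in some tight set of gain 0.
\end{lemma}

\begin{proof}
An application of the rule raises the gain of only one port, the base, from 0 to 1. Its partners have gain $-1$. So pairs that are tight at $X$ continue to have gain at most 0. Lemma~\ref{lem:pairs} gives the first assertion.

For the second, $X$ itself serves for every port that is not a base. Let $q$ be the base of $N$. If $\sigma(N)=1$, use the set stored with $-\one_N$. If $\sigma(N)=-1$ then $q$ has gain 1, so any partner $h$ has gain $-1$. If $\sigma(N)=0$ then no partner has gain 1, and since the rule does not apply some partner $h$ has gain 0. In the last two cases use $X\oplus\{q,h\}$.
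\end{proof}

Let $\theta^*$ be the minimum of the following quantities, or $\infty$ if there are none:
\begin{itemize}
\item $y(N)$, for each blossom $N$ with $\sigma(N)=-1$;
\item $(g(X)-g(X\oplus Q))/\gamma$, for each pair $Q$ of gain $\gamma>0$ with $X\oplus Q$ feasible.
\end{itemize}
Then $\theta^*>0$. The step replaces $y$ by $y+\theta\sigma$. For $\theta\le\theta^*$ no pair improves $X$ afterwards, so $X$ stays tight.

A short step takes $\theta=\min\{1,\theta^*\}/2$. A full step takes $\theta=\theta^*$ and then deletes the blossoms whose duals have become 0. To update $X$ it computes a lift before changing the duals. The lift stays tight, and its projection to the new $P$ is the new partial solution.

A full step lowers $L^*$ by $\theta$, since the root is the only exposed node with $\sigma\ne0$. So if $\theta^*=\infty$ in a full step, \eqref{eq:weak} shows that no factor exists, and the algorithm halts.

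\begin{lemma}\label{lem:step}
A completed dual step of either kind produces a structure.
\end{lemma}

\begin{proof}
Condition (I1) is clear, since the root has $\sigma=1$. In this proof $P$ and $P_l$ refer to the list before any deletion. Let $\Lambda$ consist of the configurations that are tight before the step and project to a set of gain 0. They remain tight. The change in $L$ depends only on the projection to $P$. So a configuration that is tight after the step, and has the same projection as a member of $\Lambda$, is itself in $\Lambda$.

Let $p$ be created by a surviving blossom $B_l$ from the pair $\{i,j\}$. Let $q$ be its ancestor in $P$, possibly $p$ itself. By Lemma~\ref{lem:direction} choose $\alpha\in\Lambda$ with $q$ off, taking $P(\alpha)=X$ if $q\notin X$. Consider the members of $\Lambda$ with projection $P(\alpha)$. At each of them, every port from $q$ down to $p$ is reversible whenever it is off. This follows from Lemma~\ref{lem:shrink}(i) for a port that has just been created, and from (I3) for the others. So by descent we may assume $\alpha$ clears $p$. This proves (I2) for the new list.

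For (I3) we check the hypothesis of Lemma~\ref{lem:transfer} in the new list. Let $\alpha'$ be tight after the step, clear $p$ in the new list, and agree with $\alpha$ on the ports of the new maximal nodes. Then $P(\alpha')=P(\alpha)$, so $\alpha'\in\Lambda$. Hence some $\alpha''\in\Lambda$ has $P_{l-1}(\alpha'')=P_{l-1}(\alpha')\oplus\{i,j\}$.

Let $\Pi$ be the port set of the level just before $B_l$ in the new list. It is $P_{l-1}$, except that ports created by deleted blossoms earlier than $B_l$ are replaced by their pairs. The deleted blossoms were maximal, so the ports of those pairs now have no parent. Thus $\Pi(\alpha')\oplus\Pi(\alpha'')$ consists of $i$, $j$ and ports with no parent.

Apply (EX) for $g_\Pi-U_\Pi$ to these two sets and $i$. Let $x$ be the port it supplies. If $x\ne j$ the flip turns on $p$ and all its ancestors in both sets, and changes no other port above $\Pi$. The two values of $g_\Pi$ would then add up to more than $2L^*$. So $x=j$, the terms $U_\Pi$ are unchanged, and $\Pi(\alpha')\oplus\{i,j\}$ is tight. This is reversibility of $p$ at $\alpha'$ in the new list.
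\end{proof}

\subsection{The algorithm and its running time}

Start with no blossoms, $y=0$ and $X=P_0(\alpha_0)$. While some node is exposed, choose one as the root and run a {\em phase}, which repeats the following.

\begin{enumerate}
\item Search from $X$ and the root.
\item If there is a conflict, shrink a blossom, search again and make a short step.
\item Otherwise, if $+\one_N$ is recorded for an exposed node $N$, replace $X$ by the set stored with that label and end the phase.
\item Otherwise make a full step.
\end{enumerate}

By \eqref{eq:label} the set in line 3 is a partial solution with two fewer exposed nodes. When no node is exposed we return a lift $\alpha$ of $X$. By Lemma~\ref{lem:lift} and \eqref{eq:parity}, every node of every level has count 1 in $\alpha$. So $\alpha$ is a factor with $w(\alpha)=L^*$, and it is maximum by \eqref{eq:weak}.

It remains to bound the length of a phase. Observe that the exposed nodes other than the root stay the same throughout a phase. They are never children of a new blossom, they have $\sigma=0$ in a full step, and a short step deletes nothing.

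\begin{lemma}\label{lem:outer}
A blossom is not deleted during the phase in which it is created.
\end{lemma}

\begin{proof}
For each blossom $B$ created in the phase let $\alpha_B$ be a lift of $X^-$, taken just before $B$ is shrunk. We show by induction on dual steps that as long as $B$ is maximal, it has $\sigma(B)=1$ and $\alpha_B$ stays tight. This suffices. Only maximal blossoms are deleted, and once $B$ becomes a child it stays inside a blossom created in the same phase.

Consider one dual step, and take these maximal blossoms from newest to oldest. The newest is the root $R$, and $\sigma(R)=1$. Since $\alpha_B$ is tight, Lemma~\ref{lem:direction} gives
\begin{equation}\label{eq:outer}
\sum_{N\text{ maximal}}\sigma(N)\big(n_N(\alpha_B)-n_N(X)\big)\le0.
\end{equation}
The inconsistent edges of $\alpha_B$ lie in $B$ and in the exposed nodes other than the root. Those exposed nodes have count 0 in both $\alpha_B$ and $X$. Every remaining $N\ne B$ has an odd count in $\alpha_B$, by \eqref{eq:parity}.

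If such an $N$ existed when $B$ was created, at any level, its count is 1 in both $\alpha_B$ and $X$. If it was created later then $\sigma(N)=1$, so its term is nonnegative. If it is $R$, its term is at least 1.

For $B=R$ every term of \eqref{eq:outer} is 0. For $B\ne R$ the term of $B$ is $-\sigma(B)$ and the others add up to at least 1. So $\sigma(B)=1$ and \eqref{eq:outer} holds with equality. In both cases $\alpha_B$ has gain 0 and stays tight.
\end{proof}

\begin{lemma}\label{lem:count}
There are $O(m^2)$ full steps in any part of a phase during which the blossom list does not change.
\end{lemma}

\begin{proof}
The set $X$ and the root are fixed during this time. Compare two consecutive full steps. The sets $X_s$ of the first search have gain 0, so they stay tight. By Lemma~\ref{lem:rigid} a label determines its set. Hence the second search records every label of the first.

Suppose it records no other label. Let $\mathcal Z$ be the set of nodes with $\sigma=0$ after the first extension. The proof of Lemma~\ref{lem:direction} shows that each base in $\mathcal Z$ has a partner in $\mathcal Z$. These pairs have gain 0 and stay tight. So no node of $\mathcal Z$ can be the first of $\mathcal Z$ to be changed by the second extension. Thus the new zero set contains $\mathcal Z$.

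The containment is strict. Otherwise the two steps have the same $\sigma$. But the pair that determined the first $\theta^*$ is now tight and has positive gain, contrary to Lemma~\ref{lem:direction}.

So the number of labels and the size of the zero set increase lexicographically. Both are at most $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
There are at most $m$ phases. The list never has more than $2m$ blossoms, so Lemma~\ref{lem:outer} shows a phase creates at most $2m$ and deletes at most $2m$. With Lemma~\ref{lem:count} this gives $O(m^4)$ iterations in all.

An iteration needs polynomially many scans of the input lists. It adds, subtracts, compares and halves polynomials in $\epsilon$ with $2m+1$ coefficients. A dual step multiplies a bound on the coefficients by a polynomial in $m$, and multiplies their common denominator by at most 4. So all numbers have polynomial length.
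\end{proof}

\section{The linear program}\label{sec:lp}

This section shows that the duals of the algorithm bound the linear program \eqref{eq:local}--\eqref{eq:cut}.

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Every factor gives a feasible 0--1 solution of the same weight. Conversely let $x$ be feasible. Choose a random configuration $\alpha$ by taking $\alpha_v=A$ with probability $x_{v,A}$, independently for each $v$. By \eqref{eq:local} each edge has expected count 1.

Consider a blossom $B$. Let $D=E(B)$. Let $T$ consist of the vertices at which an odd number of ports of $B$ are on in the empty configuration. Every edge is consistent in that configuration, so $|T|$ is odd by \eqref{eq:parity}. The supports of the ports of $B$ partition the half-edges of $D$. Hence an odd number of these ports are on at $v$ if $v\in T$ and $|\alpha_v\cap D|$ is even, or if $v\notin T$ and $|\alpha_v\cap D|$ is odd. So \eqref{eq:cut} shows that $B$ has expected count at least 1.

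Thus the expectation of $w(\alpha)$ is at most that of $L(\alpha)$, which is at most $L^*$. The objective value of $x$ is therefore at most the constant term of $L^*$. If the algorithm returns a factor, this constant term is its weight. Otherwise the algorithm finds a direction in which the constant term decreases without bound, so no feasible $x$ exists.

For the last assertion keep the feasible sets and replace the values by an arbitrary linear function of the edges. These are again valuations. So the projection and the convex hull of the factors have the same maximum in every direction.
\end{proof}

The proof uses at most $2m$ of the inequalities \eqref{eq:cut}, and their sets $D$ form a laminar family.

\paragraph{Generalizations}
Some functions that are not parity-preserving can be handled too. Give every vertex an extra edge, to be chosen exactly when its degree is odd, and suppose this turns each $w_v$ into a valuation. Attach the extra edges to the successive vertices of a new path, and let those vertices accept all even sets at value 0. Every edge set has an even number of odd-degree vertices, so each factor extends uniquely. Both theorems apply to the enlarged graph.

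Any function of two edges qualifies, because distinct even subsets of three elements are at distance 2. So we may subdivide each edge with a vertex that charges 1 when its two edges disagree. Linear programming duality then gives a min-max formula for the least number of inconsistent edges, the quantity minimized in \cite{KKR}.

\section{Restricted factors and hardness}\label{sec:app}

\subsection{Forbidden subgraphs}

We use the reduction of Iwamasa, Kobayashi and Takazawa \cite{IKT} and add weights to it.

\begin{proof}[Proof of Corollary~\ref{cor:squares}]
For each $Q\in\mathcal K$ delete the edges of $Q$ and add a vertex $r_Q$. Join $r_Q$ to each $v\in V(Q)$ by $t$ parallel edges of weight $\pi_Q(v)$. A set of edges at $r_Q$ is feasible if its multiplicities are the degrees of a proper subset of $E(Q)$.

These degree vectors form a constant-parity jump system \cite{KST}. Consequently the feasible sets at $r_Q$ form an even delta-matroid \cite{IKT}. Its size is bounded for fixed $t$. Since the weights are vertex-induced, a feasible set weighs the same as any corresponding subset of $E(Q)$.

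Finally use Tutte's gadget \cite{Tutte} for each original vertex $v$, whose degree is now $d\ge f(v)$ say. Give each of its $d$ edges a private matching vertex, and join all of these by zero weight edges to $d-f(v)$ further matching vertices. The factors of the resulting graph correspond to the $f$-factors that contain no member of $\mathcal K$, with the same weights. Apply Theorem~\ref{thm:alg}.
\end{proof}

Suppose $Q$ is a square with vertices $1,2,3,4$ in cyclic order. The eight edges at $r_Q$ form four parallel classes. Complement the edges of classes 2 and 4. The feasible sets become all sets of four edges except the unions of classes $12$, $23$, $34$, $41$ and $13$. These are the bases of the V\'amos matroid. So linear matroid parity does not apply to this reduction.

\subsection{Other parity-preserving functions}

We use the polyhedral characterization of valuations \cite{Murota97,Rincon}. A parity-preserving $\psi$ is a valuation if and only if every edge of the subdivision induced by its concave envelope joins two sets that differ in exactly two elements.

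\begin{proof}[Proof of Theorem~\ref{thm:hard}]
By the characterization there is a rational linear function $\pi$ such that $\psi+\pi$ has exactly two maximizers $A,A'$, and $d=|A\oplus A'|\ge4$. Let $\mu$ be the maximum value. We reduce from exact cover by $d$-sets, which is NP-complete for every fixed $d\ge3$.

Create a matching vertex for each point to be covered. For each of the $c$ given sets create a copy of $\psi$ whose edges have the weights $\pi$. All other edges have weight 0. Assign the $d$ edges of $A\oplus A'$ to the $d$ points of the set. An edge of $A'-A$ goes directly to its point. An edge of $A-A'$ reaches its point through a matching vertex of degree 2. An edge of $A\cap A'$ goes to a matching vertex of degree 1, which forces it to be chosen. An edge outside $A\cup A'$ goes to a matching vertex that has a pendant matching neighbor, which forces it not to be chosen.

A copy in state $A'$ covers all its points and a copy in state $A$ covers none. So a factor of weight at least $c\mu$ exists if and only if there is an exact cover.
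\end{proof}

\section{Conclusions and open problems}\label{sec:open}

For listed parity-preserving constraints, the exchange property is all that the weighted blossom algorithm needs. Several questions remain.

\begin{itemize}
\item Is the weighted problem polynomial for delta-matroids that are not even? The proof of Lemma~\ref{lem:transfer} depends on exchanging the same pair in two sets at once, which such delta-matroids need not allow.
\item Can the weighted squares of Corollary~\ref{cor:squares} be allowed to share edges?
\item Can the inequalities \eqref{eq:cut} be separated in polynomial time? The algorithm does not need to separate them.
\item We have not tried to optimize the $O(m^4)$ iterations. For bounded degree, can the time of ordinary weighted matching be achieved?
\end{itemize}

\end{document}
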